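\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cT}{{\mathcal T}}

\begin{document}

\title[Almost reducibility for several frequencies]{The almost reducibility conjecture for several frequencies and its sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For analytic one-frequency $SL(2,\R)$ cocycles, almost reducibility is decided by the slope at zero of the complexified Lyapunov exponent $L(y)$. We determine what replaces this criterion for $d$ frequencies. For almost every frequency vector, a cocycle is almost reducible if and only if $L(y)-L(0)=O(|y|^\sigma)$ for some $\sigma>d$. The exponent $d$ is optimal: at the edge of the spectrum of the $d$-frequency almost Mathieu operator with large coupling, the order of vanishing is exactly $d$. Thus the order of vanishing is either at most $d$ or infinite. This gap takes over the role that quantization of the acceleration plays for one frequency. The proof uses no smallness assumption and no duality.
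\end{abstract}

\maketitle

\section{Introduction}

A real analytic function $V$ on $\T^d=\R^d/\Z^d$ and a frequency vector $\alpha\in\R^d$ define the quasiperiodic Schr\"odinger operators
\begin{equation}\label{op}
(H_xu)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n,\qquad n\in\Z,\quad x\in\T^d .
\end{equation}
Solutions of $H_xu=Eu$ are propagated by the Schr\"odinger cocycle $(\alpha,A_E)$, where
$$
A_E(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix}.
$$
More generally, let $A:\T^d\to SL(2,\C)$ be analytic and put $A_n(z)=A(z+(n-1)\alpha)\cdots A(z)$. For small $y\in\R^d$, the complexified Lyapunov exponent is
$$
L(y)=\lim_{n\to\infty}\frac1n\int_{\T^d}\ln\|A_n(x+iy)\|\,dx .
$$
This is a nonnegative convex function. It is even when $A$ is real.

For $d=1$, Avila \cite{Aglobal} proved that $L$ is piecewise affine with slopes in $2\pi\Z$. In particular the acceleration $\omega(A)=L'(0+)/2\pi$ is an integer. His almost reducibility conjecture (ARC) is the following statement about real cocycles.

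\medskip
\noindent{\bf Conjecture} ($d=1$){\bf.} The almost reducible cocycles are exactly those with $\omega(A)=0$.
\medskip

The ARC is now a theorem of Avila \cite{A3,A2}. It was known earlier for small potentials \cite{E,AJ,HY}. Ge \cite{Ge} proved it by Aubry duality for trigonometric polynomial potentials and frequencies that are not exponentially Liouville; see also Han--Schlag \cite{HS}. The one-frequency conjecture for matrices of any size was recently settled in \cite{IM}.

In these works quantization is what makes the infinitesimal hypothesis usable, since it turns $\omega(A)=0$ into constancy of $L$ on an interval. For $d\ge2$ the function $L$ is in general not piecewise affine, so one must first ask what the conjecture should say. How flat can $L$ be at zero if the cocycle is not almost reducible? In this paper we answer this question. The threshold is the number of frequencies.

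We write $|y|=\max_j|y_j|$ for $y\in\R^d$ and $|k|=\sum_j|k_j|$ for $k\in\Z^d$. We set $\T^d_r=\{z\in\C^d/\Z^d:|\Im z|\le r\}$ and $\|F\|_r=\sup_{\T^d_r}\|F\|$. We say that $\alpha\in DC(\gamma,\tau)$ if
$$
\|k\cdot\alpha\|_{\R/\Z}\ge\gamma|k|^{-\tau},\qquad k\in\Z^d\setminus\{0\}.
$$
This forces $\tau\ge d$. Almost every $\alpha$ satisfies such a condition for every $\tau>d$.

\begin{Definition}
The cocycle $(\alpha,A)$ is almost reducible if there are $r>0$, a constant $R\in SL(2,\C)$ and analytic maps $B_j:\T^d_r\to PSL(2,\C)$ such that
$$
\|B_j(\cdot+\alpha)^{-1}A(\cdot)B_j(\cdot)-R\|_r\to0 .
$$
If $A$ is real, we require that $R\in SL(2,\R)$ and that $B_j$ map $\T^d$ into $PSL(2,\R)$.
\end{Definition}

\begin{Theorem}\label{main}
Let $\alpha\in DC(\gamma,\tau)$ and $A\in C^\omega(\T^d,SL(2,\R))$. There is $\kappa$, depending only on $\tau$, such that the following are equivalent.
\begin{enumerate}
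\item $(\alpha,A)$ is almost reducible.
\item $L$ is constant near $0$.
\item $L(y)-L(0)=O(|y|^\sigma)$ for some $\sigma>\tau$.
\item $\max_{|y|\le r}L(y)-L(0)\le r^\kappa$ for arbitrarily small $r>0$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{sharp}
Let $\alpha\in DC(\gamma,\tau)$, let $V(x)=\lambda\sum_{j=1}^d\cos2\pi x_j$ with $\lambda\geq\lambda_0(\gamma,\tau,d)$, and let $E$ be the top of the spectrum of \eqref{op}. Then $(\alpha,A_E)$ is not almost reducible, but $L(y)-L(0)=O(|y|^\sigma)$ for every $\sigma<d$.
\end{Theorem}

So for $d\geq2$, vanishing of the derivative of $L$ at zero does not imply almost reducibility. The correct invariant is the order of vanishing
$$
\nu(A)=\sup\{\sigma:\ L(y)-L(0)=O(|y|^\sigma)\}.
$$

\begin{Corollary}\label{cor}
For almost every $\alpha\in\R^d$ and every $A\in C^\omega(\T^d,SL(2,\R))$,
$$
\nu(A)\in[1,d]\cup\{\infty\},
$$
and $(\alpha,A)$ is almost reducible if and only if $\nu(A)>d$. Each of the values $1,\dots,d$ is taken by a Schr\"odinger cocycle.
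\end{Corollary}

Theorem \ref{main} follows from a statement about complex cocycles that involves only a finite range of scales. Fix a subgradient $2\pi\omega\in\R^d$ of $L$ at $0$, taking $\omega=0$ if $A$ is real or $L(0)=0$. Put
$$
\Lambda(r)=\max_{|y|\le r}\big(L(y)-L(0)-2\pi\omega\cdot y\big).
$$

\begin{Theorem}\label{finite}
Let $\alpha\in DC(\gamma,\tau)$, $A\in C^\omega(\T^d,SL(2,\C))$ and $\sigma>\tau$. There are $K=K(\sigma,\tau)$ and $r_*=r_*(A,\alpha,\sigma,\omega)>0$ with the following property. Suppose that for some $r\le r_*$,
\begin{equation}\label{hyp}
\Lambda(s)\le s^\sigma\qquad\text{for all } s\in[r^K,r].
\end{equation}
Then $(\alpha,A)$ is uniformly hyperbolic if $L(0)>0$, and almost reducible if $L(0)=0$.
\end{Theorem}

\begin{Remark}
In both cases $L$ is affine near $0$. The theorem also applies to $A(\cdot+iy_0)$. Hence $L$ cannot agree with an affine function to order higher than $\tau$ at any point of its domain, unless it is affine near that point.
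\end{Remark}

\begin{Remark}
The implication from (2) to (1) is the direct analogue of the subcritical conjecture. The point of Theorem \ref{main} is that (3) and (4) suffice: nothing is assumed to vanish on an open set. Some questions remain. We do not treat Liouville vectors or the borderline condition $o(|y|^d)$, and we do not optimize the width of the tube in (1). The example in Theorem \ref{sharp} has $L(0)>0$. For $d\ge2$ we do not know whether the exponent $d$ is also optimal among cocycles with $L(0)=0$.
\end{Remark}

The proof has two steps. In Sections \ref{s:mean} and \ref{s:point} we show that, up to time $s^{-\sigma}$, the transfer matrices on a thin tube $\T^d_s$ exceed their expected size by a factor of at most $\exp(s^{-\e})$. This is a multiscale argument in the tradition of \cite{GS,B05}. It uses the avalanche principle in its geometric form (compare \cite{OR}), and applies it even when the Lyapunov exponent is zero.

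After normalization, these matrices essentially have degree $s^{-1-\e}$. Since $\sigma>\tau$, the available time is long enough to tell all their Fourier modes apart. For $L(0)>0$ this gives uniform hyperbolicity (Section \ref{s:uh}). For $L(0)=0$ we average the iterates of a vector against a character and a Gaussian weight. The resulting frame conjugates the cocycle to a matrix whose entries are single Fourier modes, up to a very small error (Section \ref{s:ar}). Averaging iterates against a character chosen by orthogonality is an idea from \cite{A3}, and building a conjugacy from an approximate Bloch wave and its conjugate goes back to \cite{AJ}.

Theorem \ref{sharp} is proved in Section \ref{s:sharp}. Spectral edges of multi-frequency operators at large coupling were analyzed in \cite{GSV}; here a short positivity argument suffices.

\section{Preliminaries}

Throughout, $\alpha\in DC(\gamma,\tau)$. We write $e(t)=e^{2\pi it}$, and for $x\in\T^d$ we denote by $|x|$ the distance from $x$ to $0$. The letters $c,C$ denote positive constants that may change from line to line.

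\subsection{Density of orbits}
The following transference estimate is classical.

\begin{Lemma}\label{dense}
For $N\ge1$, the set $\{j\alpha:0\le j\le N\}$ is $CN^{-1/\tau}$-dense in $\T^d$.
\end{Lemma}

\begin{proof}
Choose a real Schwartz function $\psi$ on $\R^{d+1}$ with compactly supported Fourier transform, such that $f(u)=(1-\|u\|_2^2)\psi(u)^2$ has positive integral. Let $\rho=C_1N^{-1/\tau}$, and apply Poisson summation to
$$
\sum_{l\in\Z^d,\ j\in\Z}f\Big(\frac{j\alpha+l-x}{\rho},\frac{2j-N}{N}\Big).
$$
A frequency $(k,p)\in\Z^d\times\Z$ contributes only if $|k|\le C/\rho$ and $|p-k\cdot\alpha|\le C/N$. If $C_1$ and $N$ are large, this forces $(k,p)=0$. So the sum is positive, and some term has its argument in the unit ball. Bounded $N$ are covered by enlarging the constant.
\end{proof}

\subsection{Plurisubharmonic functions}
If $u$ is plurisubharmonic on a tube, its mean $\bar u(y)=\int_{\T^d}u(x+iy)\,dx$ is convex.

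\begin{Lemma}\label{psh}
Let $u$ be continuous and plurisubharmonic near $\T^d_r$. Assume that $u\le G$ on $\T^d_r$ and that $\bar u(y)\ge0$ for $|y|\le r$. Then for $|y|\le r/2$ and $0<\rho\le r$,
\begin{equation}\label{spike}
\int_{\T^d}\max_{t\in\R^d,\,|t|\le\rho}u(x+t+iy)\,dx\le\bar u(y)+CG\sqrt{\rho/r}.
\end{equation}
Consequently, for $t\in\R^d$ with $|t|\le\rho$,
\begin{equation}\label{L1}
\int_{\T^d}|u(x+t+iy)-u(x+iy)|\,dx\le CG\sqrt{\rho/r}.
\end{equation}
\end{Lemma}

\begin{proof}
We may assume $\rho\le r/16$. Let $R=\sqrt{\rho r}$, and let $u_R(z)$ be the average of $u$ over the distinguished boundary of the polydisc of radius $R$ centered at $z$. At a point $z+t$ with $|t|\le\rho$, the Poisson kernel of this polydisc is at least $1-2d\rho/R$. Since $G-u\ge0$ is plurisuperharmonic,
$$
u(z+t)\le u_R(z)+2d(\rho/R)(G-u_R(z)).
$$
The integral of $u_R(x+iy)$ in $x$ is an average of values $\bar u(y')$ with $|y'-y|\le R$. By convexity these lie in $[0,\bar u(y)+2GR/r]$. This gives \eqref{spike}. The difference in \eqref{L1} has mean zero, so its $L^1$ norm is twice the integral of its positive part. Thus \eqref{L1} follows from \eqref{spike}.
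\end{proof}

\subsection{Products of four matrices}
For $g_0,\dots,g_3\in SL(2,\C)$ and $0\le i<j\le4$, put $\ell_{ij}=\ln\|g_{j-1}\cdots g_i\|$.

\begin{Lemma}\label{four}
There is an absolute constant $C_0$ such that, if $\min_i\ell_{i,i+2}\ge\max_i\ell_{i,i+1}+C_0$, then
$$
\ell_{04}\ge\ell_{02}+\ell_{13}+\ell_{24}-\ell_{12}-\ell_{23}-C_0 .
$$
\end{Lemma}

\begin{proof}
The numbers $2\ell_{ij}$ are the mutual distances of five points of hyperbolic $3$-space. By Gromov's four-point condition \cite[Chapter III.H]{BH}, there is an absolute $\delta_0>0$ with
$$
\ell_{ik}+\ell_{jl}\le\max(\ell_{ij}+\ell_{kl},\ \ell_{il}+\ell_{jk})+\delta_0,\qquad i<j<k<l .
$$
Take $C_0=2\delta_0$. For the indices $(0,1,2,3)$, the first term of the maximum is too small by hypothesis. Hence $\ell_{03}\ge\ell_{02}+\ell_{13}-\ell_{12}-\delta_0$. It follows that $\ell_{03}+\ell_{24}\ge\ell_{02}+\ell_{34}+3\delta_0$. The indices $(0,2,3,4)$ then give $\ell_{04}\ge\ell_{03}+\ell_{24}-\ell_{23}-\delta_0$.
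\end{proof}

\subsection{Large deviations and uniform hyperbolicity}
We use the following standard facts. The first is the large deviation theorem \cite{BG,GS}; see \cite[Chapter 5]{Bbook} and \cite[Chapter 6]{DK}.

\begin{Theorem}\label{ldt}
Given $r,C_1,\epsilon>0$, there are $c>0$ and $n_0$ such that for every analytic $SL(2,\C)$-valued $A$ with $\|A\|_r\le C_1$ and every $n\ge n_0$,
$$
\mathrm{mes}\Big\{x\in\T^d:\Big|\ln\|A_n(x)\|-\int_{\T^d}\ln\|A_n\|\Big|>\epsilon n\Big\}\le e^{-n^c}.
$$
\end{Theorem}

Next, if $(\alpha,A)$ is not uniformly hyperbolic, there are $x_0\in\T^d$ and a unit vector $v$ with $\|A_n(x_0)v\|\le1$ for all $n\in\Z$ \cite{DFLY}. The cocycle $(\alpha,A_E)$ is uniformly hyperbolic exactly when $E$ is outside the spectrum \cite{J}.

Finally, the invariant directions of a uniformly hyperbolic analytic cocycle are analytic, and its Lyapunov exponent is pluriharmonic in holomorphic families (see \cite{Aglobal}). So $L$ is affine near $0$. If the cocycle is also real, the invariant directions conjugate it in $PSL(2,\R)$ to $\pm\,\mathrm{diag}(e^{\varphi},e^{-\varphi})$ with $\varphi$ real analytic. Since $\alpha$ is Diophantine, solving the cohomological equation for $\varphi$ conjugates it to a constant.

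\section{Upper bound of the averaged growth}\label{s:mean}

In Sections \ref{s:mean}--\ref{s:uh} we fix $A$, $\omega$ and $\sigma>\tau$. Constants may depend on them and on $\alpha$, and $r$ is always sufficiently small. Put
$$
u_n(z)=\ln\|A_n(z)\|-n\big(L(0)+2\pi\omega\cdot\Im z\big).
$$
These functions are plurisubharmonic and satisfy $u_{n+p}(z)\le u_n(z)+u_p(z+n\alpha)$. Moreover $\bar u_n(y)\ge n(L(y)-L(0)-2\pi\omega\cdot y)\ge0$. The quantity to be estimated is
$$
m(r)=1+\max\{u_n(z):\ 0\le n\le r^{-\sigma},\ z\in\T^d_r\}.
$$
For a given $r$ we write
$$
m=m(r),\qquad N=\lfloor r^{-\sigma}\rfloor,\qquad b=\tfrac12\big(\tfrac\sigma\tau-1\big),\qquad\delta=r^b .
$$
Then $1/\delta\le N$ and $(N^{-1/\tau}/r)^{1/2}\le C\delta$. By subadditivity,
\begin{equation}\label{triv}
u_n\le(1+n/N)m\qquad\text{on }\T^d_r,\text{ for all }n\ge0 .
\end{equation}

\begin{Proposition}\label{mean}
For $|y|\le r/2$ and $0\le n\le N/\delta$,
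$$
\bar u_n(y)\le n\Lambda(|y|)+Cm\ln^2(1/r).
$$
\end{Proposition}

\subsection{The case of positive exponent}
Assume $L(0)>0$. Let $a_n(y)=\int\ln\|A_n(x+iy)\|\,dx$ and $\epsilon=L(0)/20$. By subadditivity and the continuity of $a_n$ and $L$, we have $|a_n(y)/n-L(0)|\le\epsilon$ for all large $n$ and small $y$.

Consider the four matrices $A_n(x+jn\alpha+iy)$, $0\le j\le3$. By Theorem \ref{ldt} they satisfy the hypothesis of Lemma \ref{four} outside a set of $x$ of measure at most $n^{-1}$. On that set all the $\ell_{ij}$ are $O(n)$. Integrating, we get
$$
a_{4n}\ge3a_{2n}-2a_n-C .
$$
In terms of $d_n=2a_n-a_{2n}$ this says $d_{2n}\le d_n+C$, so $d_{2^p}\le C(p+1)$. Therefore
$$
a_{2^p}(y)-2^pL(y)=\sum_{j\ge0}2^{-j-1}d_{2^{p+j}}\le C(p+1).
$$
Writing $n$ in base two and using subadditivity gives $a_n(y)\le nL(y)+C\ln^2(2n)$ for all $n\geq1$. This proves Proposition \ref{mean} in this case.

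\subsection{The case of zero exponent}
Assume $L(0)=0$, so that $u_n=\ln\|A_n\|$. Fix $|y|\le r/2$ and regard $u_n$ as the function $x\mapsto u_n(x+iy)$ on $\T^d$.

\begin{Lemma}\label{inv}
For $n\ge N$ and every $l\in\Z$,
$$
\|u_n(\cdot+l\alpha)-u_n\|_{L^1}\le Cm\,(1+\delta n/N)^{1-\frac1{4\tau}} .
$$
\end{Lemma}

\begin{proof}
Let $t=\delta n/N$ and $J=N\lceil\sqrt t\,\rceil$. By Lemma \ref{dense} there is $0\le j\le J$ with $|l\alpha-j\alpha|\le CJ^{-1/\tau}$. By \eqref{L1} and \eqref{triv},
$$
\|u_n(\cdot+l\alpha)-u_n(\cdot+j\alpha)\|_{L^1}\le C\,\frac nN\,m\,\delta\,(N/J)^{\frac1{2\tau}}\le Cm(1+t)^{1-\frac1{4\tau}} .
$$
Also $A_n(z+j\alpha)=A_j(z+n\alpha)A_n(z)A_j(z)^{-1}$. Hence $|u_n(\cdot+j\alpha)-u_n|\le2(1+J/N)m\le Cm(1+t)^{1/2}$.
\end{proof}

\begin{Lemma}\label{double}
For $N\le n\le N/\delta$, we have $\bar u_{2n}(y)\le\bar u_n(y)+nL(y)+Cm$.
\end{Lemma}

\begin{proof}
Let $n_p=2^pn$ and $\Delta_p(x)=u_{n_{p+1}}(x)-u_{n_p}(x)$. Define
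$$
e_p(x)=C_0+\sum_{j=1}^3|u_{n_p}(x+jn_p\alpha)-u_{n_p}(x)|+\sum_{j=1}^2|u_{n_{p+1}}(x+jn_p\alpha)-u_{n_{p+1}}(x)|
$$
and $S=\sum_{p\ge0}2^{-p}e_p$. By Lemma \ref{inv}, $\int S\le Cm$.

If $\Delta_p(x)\ge e_p(x)$, then Lemma \ref{four} applies to four consecutive blocks of length $n_p$. It gives $u_{n_{p+2}}(x)\ge3u_{n_{p+1}}(x)-2u_{n_p}(x)-e_p(x)$, that is,
$$
\Delta_{p+1}(x)\ge2\Delta_p(x)-e_p(x).
$$
Suppose that $\Delta_0(x)>S(x)$. By induction on $p$,
$$
2^{-p}\Delta_p(x)\ge\Delta_0(x)-\sum_{j<p}2^{-j-1}e_j(x)\ge\Delta_0(x)-S(x)+2^{-p}e_p(x),
$$
and the last expression exceeds $2^{-p}e_p(x)$, so the induction continues. By Kingman's theorem, $2^{-p}\Delta_p\to nL(y)$ almost everywhere. Thus $\Delta_0\le nL(y)+S$ almost everywhere on the set $\{\Delta_0>S\}$. The same inequality is trivial off this set. Now integrate.
\end{proof}

We can now finish the proof of Proposition \ref{mean}. For $n\le N$ it is trivial. Otherwise write $n=2^pn'+n''$ with $N\le n'<2N$ and $0\le n''<2^p\le1/\delta\le N$. Applying Lemma \ref{double} $p$ times and using \eqref{triv}, we get
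$$
\bar u_n(y)\le\bar u_{2^pn'}(y)+m\le nL(y)+Cm(p+1).
$$
Since $p\le C\ln(1/r)$, the proposition follows. \qed

\section{A pointwise bound in a thin tube}\label{s:point}

Let $\eta=b/(2\sigma)$. We first pass from the radius $r$ to the radius $r^{1+\eta}$ with only a logarithmic loss.

\begin{Lemma}\label{rec}
Let $r'=r^{1+\eta}$. If $\Lambda(r')\le(r')^\sigma$, then $m(r')\le Cm(r)\ln^2(1/r)$.
\end{Lemma}

\begin{proof}
Let $z=x+iy\in\T^d_{r'}$ and $n\le(r')^{-\sigma}\le2N\delta^{-1/2}$. If $n\le N$, then $u_n(z)\le m$. Otherwise write $n=p+N$. For each $0\le j\le N$, split the product into pieces of lengths $j$, $p$ and $N-j$. This gives
\begin{equation}\label{split}
u_n(z)\le u_p(z+j\alpha)+2m .
\end{equation}
Apply \eqref{spike} to $u_p$, with $G=C\delta^{-1/2}m$ and with $\rho=CN^{-1/\tau}$ as in Lemma \ref{dense}. We find $x_1\in\T^d$ such that
$$
\max_{|t|\le\rho}u_p(x_1+t+iy)\le\bar u_p(y)+C\delta^{1/2}m .
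$$
By Lemma \ref{dense} we may choose $j$ in \eqref{split} with $|x+j\alpha-x_1|\le\rho$. Hence $u_n(z)\le\bar u_p(y)+Cm$. We conclude by Proposition \ref{mean}, because $p\Lambda(r')\le1$.
\end{proof}

From now on put
$$
\e=\frac{\sigma-\tau}{20\tau},\qquad K=(1+\eta)^J,
$$
where $J\geq1$ is the least integer with $\e(1+\eta)^J\ge\sigma+1$. These numbers depend only on $\sigma$ and $\tau$.

\begin{Proposition}\label{growth}
Assume \eqref{hyp} with $r$ small. Let $s=r^K$ and $M=s^{-\e}$. Then
$$
u_n(z)\le M\qquad\text{for all } z\in\T^d_s,\quad 0\le n\le s^{-\sigma}.
$$
\end{Proposition}

\begin{proof}
Trivially $m(r)\le Cr^{-\sigma}$. Applying Lemma \ref{rec} $J$ times gives
$$
m(s)\le Cr^{-\sigma}\ln^{2J}(1/r)\le r^{-\sigma-1}\le s^{-\e}.\qedhere
$$
\end{proof}

\section{Uniform hyperbolicity}\label{s:uh}

\begin{Proposition}\label{uh}
If $L(0)>0$ and \eqref{hyp} holds with $r$ small, then $(\alpha,A)$ is uniformly hyperbolic.
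\end{Proposition}

\begin{proof}
Let $s,M$ be as in Proposition \ref{growth}, and let $n=\lfloor s^{-\sigma}/2\rfloor$. Choose $k\in\Z^d$ nearest to $2n\omega$ and set
$$
F(z)=e^{-2nL(0)}e(k\cdot z)A_{2n}(z),\qquad S=\sup_{\T^d}\|F\|.
$$
Then $\|F\|_s\le e^{2M}$, and $S\ge1$ because $\bar u_{2n}(0)\ge0$. The three lines theorem gives $\|F\|_{s/M}\le e^2S$. By Cauchy's estimate, the Lipschitz constant of $F$ on $\T^d$ is at most $CSM/s$.

Suppose that $(\alpha,A)$ is not uniformly hyperbolic. Take $x_0$ and a unit vector $v$ with $\|A_j(x_0)v\|\le1$ for all $j\in\Z$. Let $W\in SU(2)$ have first column $v$, and write
$$
A_n(x_0)W=(p_1,p_2),\qquad A_{-n}(x_0)W=(q_1,q_2)
$$
in columns. Then $\|p_1\|,\|q_1\|\le1$ and $\|p_2\|,\|q_2\|\le e^{nL(0)+M}$. The rows of $(q_1,q_2)^{-1}$ have norms $\|q_2\|$ and $\|q_1\|$. So at $x_1=x_0-n\alpha$,
$$
\|A_{2n}(x_1)\|=\|(p_1,p_2)(q_1,q_2)^{-1}\|\le\|p_1\|\|q_2\|+\|p_2\|\|q_1\|\le2e^{nL(0)+M}.
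$$
Since $M=o(n)$, it follows that
$$
\|F(x_1+j\alpha)\|\le2e^{M-nL(0)}\|A\|_0^{2j}\le\tfrac12,\qquad0\le j\le cn .
$$
These points are $Cs^{\sigma/\tau}$-dense by Lemma \ref{dense}. The Lipschitz bound therefore gives
$$
S\le\tfrac12+CSs^{\sigma/\tau-1-\e}.
$$
As $\e<\sigma/\tau-1$ and $S\ge1$, this is impossible for small $s$.
\end{proof}

\section{Almost reducibility}\label{s:ar}

\subsection{Statement of the criterion}
In this section constants depend only on $d,\gamma,\tau$, and $M_0$ is a large constant of this kind. For $0<r\le1$ and an integer $N$, we say that $A$ satisfies $H(r,M,N)$ if
\begin{equation}\label{H}
M\ge M_0,\qquad M^{10\tau}r^{-\tau}\le N\le e^M,\qquad\|A_n\|_r\le e^M\ \text{ for }0\le n\le N .
\end{equation}

\begin{Theorem}\label{crit}
If $L(0)=0$ and $A$ satisfies $H(r,M,N)$, then $(\alpha,A)$ is almost reducible on $\T^d_{r/2}$. The limit $R$ lies in $SU(2)$, and in $SO(2)$ if $A$ is real.
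\end{Theorem}

\subsection{Conjugation to a nearly constant cocycle}

\begin{Lemma}\label{step}
Assume $H(r,M,N)$ and let $r'=r(1-1/M)$. There are $P\in\{M^2,M^4\}$, an analytic map $B:\T^d_{r'}\to PSL(2,\C)$ and a matrix $R\in SL(2,\C)$ such that
$$
\|B\|_{r'},\ \|R\|\le e^{CP/M},\qquad\|B(\cdot+\alpha)^{-1}A(\cdot)B(\cdot)-R\|_{r'}\le e^{-P}.
$$
If $A$ is real, so are $B$ and $R$.
\end{Lemma}

\begin{proof}
{\it Step 1: the frame.} For $\C^2$-valued functions put
$$
(\cT f)(z)=A(z-\alpha)f(z-\alpha),\qquad[f,g]=\det(f,g).
$$
Since $\det A=1$,
\begin{equation}\label{cov}
[\cT f,\cT g](z)=[f,g](z-\alpha).
\end{equation}
Let $T=N/M$. By submultiplicativity, $\|A_n\|_r\le e^{M+|n|/T}$ for all $n\in\Z$. Let $w_n=e^{-n^2/T^2}$, and define
$$
\Phi_\vartheta f=\sum_{n\in\Z}w_n\,e(-n\vartheta)\,\cT^nf,\qquad\vartheta\in\R/\Z .
$$
This operator commutes with $\cT$. Take the constant vector $v=(1,-i)^t$, so that $[v,\bar v]=2i$, and put
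$$
X=\Phi_\vartheta v,\qquad Y=\Phi_{-\vartheta}\bar v .
$$
The functions $X,Y,\cT X,\cT Y$ are bounded by $e^{CM}$ on $\T^d_r$. Define the matrix $B_0$ by $B_0v=X$ and $B_0\bar v=Y$. If $A$ is real, then $Y=\bar X$ on $\T^d$, so $B_0$ is real. By \eqref{cov},
$$
\int_0^1\det B_0(z)\,d\vartheta=\frac1{2i}\sum_nw_n^2\,[\cT^nv,\cT^n\bar v](z)=\sum_nw_n^2\ge1 .
$$
We may therefore fix $\vartheta$ such that $d_0=\int_{\T^d}\det B_0$ has real part at least $1$.

\smallskip
{\it Step 2: determinants are single Fourier modes.} Let $f,g\in\{v,\bar v,\cT v,\cT\bar v\}$ and $D=[\Phi_{\vartheta_1}f,\Phi_{\vartheta_2}g]$. Put $g_l=[\cT^lf,g]$, so that $\|g_l\|_r\le e^{CM+|l|/T}$. By \eqref{cov}, $[\cT^{n+l}f,\cT^ng](z)=g_l(z-n\alpha)$. Hence
$$
\widehat D(k)=\sum_l\widehat g_l(k)\,e(-l\vartheta_1)\sum_nw_{n+l}w_n\,e(-n\xi),\qquad\xi=\vartheta_1+\vartheta_2+k\cdot\alpha .
$$
We have $w_{n+l}w_n=e^{-l^2/2T^2}e^{-2(n+l/2)^2/T^2}$. By Poisson summation, the inner sum has modulus at most $CTe^{-l^2/2T^2}\exp(-T^2\|\xi\|_{\R/\Z}^2)$. Since $T\le e^M$,
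\begin{equation}\label{coef}
|\widehat D(k)|\le e^{CM}e^{-2\pi r|k|}\exp\big(-T^2\|\vartheta_1+\vartheta_2+k\cdot\alpha\|^2_{\R/\Z}\big).
\end{equation}

Let $K_0=M^5/r$ and $\zeta=\frac\gamma2(2K_0)^{-\tau}$. By \eqref{H}, $T\zeta\ge M^3$ and $r^{-1}\le e^M$. The Diophantine condition shows that at most one $k$ with $|k|\le K_0$ satisfies $\|\vartheta_1+\vartheta_2+k\cdot\alpha\|_{\R/\Z}<\zeta$. By \eqref{coef}, the remaining modes with $|k|\le K_0$ contribute at most $e^{CM-M^6}$ on $\T^d_{r'}$. The modes with $|k|>K_0$ contribute at most $e^{CM-\pi M^4}$. So on $\T^d_{r'}$ the function $D$ equals a single Fourier mode up to $O(e^{-3M^4})$.

For $[X,Y]$, $[\cT X,Y]$ and $[X,\cT Y]$ we have $\vartheta_1+\vartheta_2=0$, so the surviving mode is $k=0$. For $[X,\cT X]$ it is some $k_0$ with $|k_0|\le K_0$, and for $[\cT Y,Y]$ it is $-k_0$. If no mode survives in these last two, we take $k_0=0$.

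\smallskip
{\it Step 3: the conjugacy.} By Step 2, $\det B_0=d_0+O(e^{-3M^4})$ on $\T^d_{r'}$. So $B_1=B_0/\sqrt{\det B_0}$ is analytic there, has determinant one and has norm at most $e^{CM}$. By Cramer's rule,
$$
\cT X=\frac{[\cT X,Y]X+[X,\cT X]Y}{[X,Y]},\qquad\cT Y=\frac{[\cT Y,Y]X+[X,\cT Y]Y}{[X,Y]} .
$$
Hence, in the orthogonal basis $v,\bar v$,
$$
B_1(z+\alpha)^{-1}A(z)B_1(z)=\begin{pmatrix}a_1&b_2\,e(-k_0\cdot z)\\b_1\,e(k_0\cdot z)&a_2\end{pmatrix}+O(e^{-2M^4}),\qquad z\in\T^d_{r'},
$$
with constants satisfying $|a_j|\le e^{CM}$ and $|b_j|\le e^{CM-2\pi r|k_0|}$.

If $|k_0|>M^3/r$, the off-diagonal entries are at most $e^{CM-2\pi M^2}$ on $\T^d_{r'}$. We then take $B=B_1$ and $P=M^2$.

If $|k_0|\le M^3/r$, let $S(z)=\mathrm{diag}\big(e(-k_0\cdot z/2),e(k_0\cdot z/2)\big)$ in the same basis. For real $z$ this is a real rotation. It is periodic up to sign, and $\|S\|_{r'}\le e^{\pi M^3}$. Conjugation by $S$ makes the displayed matrix constant and multiplies the error by at most $e^{2\pi M^3}$. We then take $B=B_1S$ and $P=M^4$.

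In both cases let $R=B(\alpha)^{-1}A(0)B(0)$.
\end{proof}

\subsection{Iteration}

\begin{Lemma}\label{iter}
In Lemma \ref{step}, assume also that $L(0)=0$, and let $t=e^{-P/10}$. Then $(\alpha,A)$ is conjugate on $\T^d_{r'}$ to a cocycle within $Ct$ of a constant in $SU(2)$. If $A$ is real, the conjugacy is real and the constant lies in $SO(2)$. Moreover, $A$ satisfies $H(r',P,\lfloor1/t\rfloor)$.
\end{Lemma}

\begin{proof}
We first claim that the spectral radius of $R$ is at most $e^{t/4}$. Otherwise $R$ has an eigenvalue $\mu$ with $|\mu|>e^{t/4}$, and it is diagonalized by a matrix with condition number at most $C\|R\|/t\le e^{P/5}$. The cocycle is then conjugate to $\mathrm{diag}(\mu,\mu^{-1})+O(e^{-4P/5})$. Such matrices preserve the cone $\{|\xi_2|\le|\xi_1|\}$ and uniformly expand the first coordinate in it. This contradicts $L(0)=0$.

Triangularizing $R$ by a unitary matrix, we get $\|R^n\|\le(1+|n|\|R\|)e^{t|n|/4}$. Hence
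$$
Q=\sum_{n\in\Z}e^{-t|n|}(R^n)^*R^n
$$
satisfies $1\le Q\le C\|R\|^2t^{-3}$ and $R^*QR\le e^tQ$. The matrix $G=(\det Q)^{1/4}Q^{-1/2}$ has determinant one, is real if $R$ is, and satisfies
$$
\|G\|^2\le e^{P/5},\qquad\|G^{-1}RG\|\le e^{t/2}.
$$
By the polar decomposition, $G^{-1}RG$ is within $Ct$ of $SU(2)$, and of $SO(2)$ in the real case. The map $BG$ conjugates $A$ to within $e^{-4P/5}$ of this matrix, which proves the first assertion.

The conjugated cocycle has norm at most $e^t$ on $\T^d_{r'}$. So for $0\le n\le1/t$,
$$
\|A_n\|_{r'}\le\|BG\|_{r'}^2\,e^{nt}\le e^P .
$$
Finally $P^{10\tau}(r')^{-\tau}\le\lfloor1/t\rfloor\le e^P$, because $r^{-\tau}\le e^M$ and $P\ge M^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Apply Lemma \ref{iter} repeatedly to the same cocycle $A$. The successive parameters satisfy $M_{j+1}\ge M_j^2$ and $r_{j+1}=r_j(1-1/M_j)$, so $r_j\ge r/2$ for all $j$. We obtain conjugates of $A$ on $\T^d_{r/2}$ whose distance to constants in $SU(2)$, or $SO(2)$, tends to zero. Pass to a subsequence along which these constants converge.
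\end{proof}

\subsection{Proof of Theorems \ref{finite} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{finite}]
If $L(0)>0$, apply Proposition \ref{uh}. If $L(0)=0$, Proposition \ref{growth} gives $\|A_n\|_s\le e^M$ for $0\le n\le N=\lfloor s^{-\sigma}\rfloor$, where $M=s^{-\e}$. For small $s$,
$$
M^{10\tau}s^{-\tau}=s^{-(\sigma+\tau)/2}\le N\le e^M .
$$
Thus $H(s,M,N)$ holds, and Theorem \ref{crit} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The Lyapunov exponent is continuous at a constant cocycle $R$. This follows from upper semicontinuity if $R$ has spectral radius one, and from an invariant cone otherwise. It is also invariant under conjugacy at each height $y$. So (1) implies that $L(y)$ equals the logarithm of the spectral radius of $R$ for all small $y$, which is (2). Clearly (2) implies (3) and (4).

If (3) holds, then \eqref{hyp} holds for all small $r$ with a slightly smaller $\sigma>\tau$. For (4), take $\sigma=\tau+1$ and $\kappa=\sigma K(\sigma,\tau)$. If $\Lambda(r)\le r^\kappa$, then $\Lambda(s)\le r^{K\sigma}\le s^\sigma$ for $s\in[r^K,r]$, so \eqref{hyp} holds again. By Theorem \ref{finite}, the cocycle is almost reducible or uniformly hyperbolic. In the latter case it is conjugate to a constant. This gives (1).
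\end{proof}

\section{Sharpness of the exponent}\label{s:sharp}

Adding a constant to the potential of Theorem \ref{sharp}, we write
$$
V=-\lambda q,\qquad q(x)=\sum_{j=1}^d(1-\cos2\pi x_j),\qquad8|x|^2\le q(x)\le2\pi^2d|x|^2 .
$$
The top $E$ of the spectrum then lies in $[0,2]$, and $E-H_x\ge0$ for every $x$. A function $f$ on $\T^d$ also denotes the diagonal operator with entries $f(x+n\alpha)$.

Herman's bound \cite{H} gives $L(0)\ge\ln(\lambda/2)>0$. An almost reducible cocycle with $L(0)>0$ is conjugate to a small perturbation of a hyperbolic constant, so it is uniformly hyperbolic. Since $E$ is in the spectrum, $(\alpha,A_E)$ is not almost reducible. It remains to bound $L(y)-L(0)$.

\subsection{A lower bound for the operator}
Let $\chi_s$ be the indicator function of $\{|x|\le s\}$. The next lemma says that only phases within distance $s$ of the origin produce spectrum within $s^2$ of $E$.

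\begin{Lemma}\label{gap}
If $\lambda\ge\lambda_0$, then $E-H_x+\lambda\chi_s\ge s^2$ for all $x\in\T^d$ and $0<s<1$.
\end{Lemma}

\begin{proof}
In this proof constants depend only on $d,\gamma,\tau$. For $0\le t\le s^2$ and a finite interval $I\subset\Z$, let $P_I(x,t)$ be the determinant of the restriction of $E-t-H_x+\lambda\chi_s$ to $I$. Put $\tilde q=q+\chi_s$. We prove by induction on $|I|$ that, for all $x$ and all such $t$,
\begin{equation}\label{det}
P_I(x,t)\ge\prod_{n\in I}\frac\lambda2\,\tilde q(x+n\alpha).
\end{equation}
Since $\tilde q>0$, the lemma then follows from Sylvester's criterion.

Write $P_\ell=P_{[1,\ell]}$, $P_0=1$ and $h_\ell=1/(P_{\ell-1}P_\ell)$. After a translation we may assume that $I=[-a,b]$ with $a,b\geq0$, and that $|x|\le|x+n\alpha|$ for $n\in I$. The potential is even, so the Schur complement at the site $0$ and the usual series for a continued fraction give $P_I(x,t)=P_a(-x,t)P_b(x,t)\,g$, where
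$$
g=E-t+\lambda\tilde q(x)-\sum_{\ell=1}^bh_\ell(x,t)-\sum_{\ell=1}^ah_\ell(-x,t).
$$
It is enough to show that $g\ge\lambda\tilde q(x)/2$.

Note that $|n\alpha|\ge\gamma|n|^{-\tau}$ for $n\ne0$. Call $x'$ {\it $\ell$-free} if $|x'+n\alpha|\ge\gamma\ell^{-\tau}/2$ for $1\le n\le\ell$. At most $1+C\ell2^{-p/\tau}$ of these $n$ satisfy $|x'+n\alpha|\le2^{-p}$. Summing over $p\le C\ln(2\ell)$ shows that $\prod_{n=1}^\ell q(x'+n\alpha)\ge C^{-\ell}$ for $\ell$-free $x'$. By the induction hypothesis, for such $x'$ and $\ell<|I|$,
\begin{equation}\label{free}
P_{\ell-1}(x',t)\ge C^{-\ell}\lambda^{\ell-1},\qquad P_\ell(x',t)\ge C^{-\ell}\lambda^\ell,\qquad0<h_\ell(x',t)\le C^\ell\lambda^{1-2\ell}.
\end{equation}
For $n\in I$ we have $|n\alpha|\le2|x+n\alpha|$. So $x$ is $\ell$-free for $\ell\le b$, and $-x$ is $\ell$-free for $\ell\le a$. If $|x|\le s$, then \eqref{free} gives $g\ge\lambda\tilde q(x)-1-C/\lambda\ge\lambda\tilde q(x)/2$.

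Suppose now that $|x|>s$, so that $t\le|x|^2$. Let $\ell_1$ be the largest $\ell\le\max(a,b)$ with $|x|\le\gamma\ell^{-\tau}/4$, or $0$ if there is none. For a term of $g$ with $\ell>\ell_1$ we have $|x|>\gamma\ell^{-\tau}/4$. By \eqref{free}, such a term is at most $C^\ell\lambda^{1-2\ell}|x|^2$.

For $\ell\le\ell_1$, every $x'$ with $|x'|\le|x|$ is $\ell$-free, and $\chi_s(x'+n\alpha)=0$ for $1\le n\le\ell$. On this set $P_\ell$ is smooth in $(x',t)$, with derivatives of order at most two bounded by $(C\lambda)^\ell$. By \eqref{free}, the derivatives of $h_\ell$ of order at most two are bounded by $C^\ell\lambda^{1-2\ell}$. Taylor's formula gives
$$
h_\ell(x,t)+h_\ell(-x,t)\le2h_\ell(0,0)+C^\ell\lambda^{1-2\ell}|x|^2 .
$$
Finally, the restriction of $E-H_0$ to $[-\ell_1,\ell_1]$ is nonnegative. Its Schur complement at $0$ is $E-2\sum_{\ell\le\ell_1}h_\ell(0,0)$, which is therefore nonnegative. Adding up, and using that all the $h_\ell$ involved are positive,
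$$
g\ge\lambda q(x)-t-C\lambda^{-1}|x|^2\ge\lambda q(x)/2 .\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
Fix $\lambda\geq\lambda_0$ and an integer $p>d$. Constants may now depend on both. For small $s>0$ define
$$
\beta_s(z)=2(1+2\pi^2d)^p\Big(\frac{s^2}{s^2+q(z)}\Big)^p .
$$
On $\T^d$ we have $\beta_s\ge2\chi_s$. Also
$$
|q(x+iy)-q(x)|\le C(|x||y|+|y|^2),\qquad\Re q(x+iy)\ge q(x)-C|y|^2 .
$$
If $c$ is small and $|y|\le cs$, it follows that $|\beta_s(x+iy)/\beta_s(x)-1|\le1/2$. Lemma \ref{gap} then gives
$$
\Re(E-H_z+\lambda\beta_s)\ge s^2/2,\qquad z\in\T^d_{cs}.
$$
Hence every restriction $J$ of $E-H_z+\lambda\beta_s$ to an interval satisfies $\|J^{-1}\|\le2s^{-2}$.

Let $L_s(y)$ be the complexified Lyapunov exponent at the energy $E$ for the potential $V-\lambda\beta_s$. Let $D_n(z)$ be the determinant of the restriction to $[0,n-1]$. Up to sign, the entries of the transfer matrix are $D_n$ and the determinants obtained by deleting one or both endpoints. By Cramer's rule these are at most $Cs^{-4}|D_n|$. Therefore
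$$
L_s(y)=\lim_{n\to\infty}\frac1n\int_{\T^d}\ln|D_n(x+iy)|\,dx,\qquad|y|\le cs .
$$
Since $D_n$ has no zeros in the tube, each integral is affine in $y$. It is also even. So
\begin{equation}\label{flat}
L_s(y)=L_s(0),\qquad|y|\le cs .
\end{equation}

For a diagonal matrix $W$, expanding $\det(1+J^{-1}W)$ in principal minors gives
$$
|\det(J+W)|\le|\det J|\prod_n\big(1+\|J^{-1}\|\,|W_n|\big).
$$
Moreover $\beta_s(x)\le C(s/|x|)^{2p}$, so
$$
\int_{\T^d}\ln\big(1+Cs^{-2}\beta_s(x)\big)\,dx\le Cs^{d(1-1/p)} .
$$
We apply the determinant inequality to each entry of the transfer matrix, in two ways. Passing from $\beta_s$ to $0$ at height $y$ gives
\begin{equation}\label{up}
L(y)\le L_s(y)+Cs^{d(1-1/p)},\qquad|y|\le cs .
\end{equation}
Passing from $\beta_{s/2}$ to $\beta_s$ on $\T^d$, where $0\le\beta_s-\beta_{s/2}\le\beta_s$, gives
\begin{equation}\label{down}
L_s(0)\le L_{s/2}(0)+Cs^{d(1-1/p)} .
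\end{equation}

As $s\to0$, $\beta_s\to0$ boundedly and almost everywhere on $\T^d$. The Lyapunov exponent is the infimum of its finite-scale averages, so $\limsup_{s\to0}L_s(0)\le L(0)$. Summing \eqref{down} over $s,s/2,s/4,\dots$ yields $L_s(0)\le L(0)+Cs^{d(1-1/p)}$. Combining this with \eqref{flat} and \eqref{up} for $s=|y|/c$, we obtain
$$
L(y)-L(0)\le C|y|^{d(1-1/p)} .
$$
Since $p$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Corollary \ref{cor}}
For almost every $\alpha$ and each $j\le d$, the vector $(\alpha_1,\dots,\alpha_j)$ is Diophantine with every exponent $\tau>j$. Fix such an $\alpha$. We always have $\nu(A)\ge1$, because $L$ is convex and hence locally Lipschitz. If $\nu(A)>d$, Theorem \ref{main} shows that $(\alpha,A)$ is almost reducible and that $\nu(A)=\infty$. Conversely, almost reducibility implies $\nu(A)=\infty$.

Finally, take the cocycle of Theorem \ref{sharp} in the first $j$ variables. It has $\nu\ge j$ by that theorem, and $\nu\le j$ by Theorem \ref{main} on $\T^j$. Regarding it as a cocycle over $\T^d$ does not change $\nu$. \qed

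\end{document}
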